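\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Symplectic cones of surfaces of general type]{Deformations of K\"ahler forms and symplectic cones of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of T.-J.~Li predicts which cohomology classes on a minimal K\"ahler surface with $b^+>1$ contain a symplectic form. We prove it for an infinite family of simply connected surfaces of general type. For every complete intersection of general type, we prove it away from a locally finite union of $2$-planes.

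The symplectic forms are obtained by deforming a K\"ahler form by the real part of a holomorphic $2$-form. To reach a given class, we degenerate the surface so that an ALE space or a K3 surface bubbles off.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{symplectic cone} $\mathcal{C}_M\subset H^2(M;\R)$ of a closed oriented $4$-manifold $M$ is the set of classes of symplectic forms which induce the given orientation. It is an open subset of $\{e^2>0\}$.

When $b^+=1$, the cone was determined by Li--Liu \cite{LL}, who inflate along the holomorphic curves supplied by Seiberg--Witten theory. When $b^+>1$, that theory supplies very few curves, and it also imposes a constraint. If $M$ is a minimal surface of general type with canonical class $K$, then work of Taubes shows that $\mathcal{C}_M$ lies in
$$
\mathcal{P}_M=\{e\in H^2(M;\R): e^2>0,\ e\cdot K\neq 0\}.
$$

\medskip
\noindent\textbf{Question.} \emph{Does every class in $\mathcal{P}_M$ contain a symplectic form?}
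\medskip

Li \cite{Li} raised this question for all minimal K\"ahler surfaces with $b^+>1$, dropping the condition on $e\cdot K$ when $K=0$. The affirmative answer is known as the symplectic cone conjecture. It holds for the torus and the K3 surface (see \cite{Ge,Li}), and for $T^2\times\Sigma_g$ by Dorfmeister--Li \cite{DL}. There are further results on elliptic surfaces by Hamilton and by Dorfmeister--Li. To our knowledge, the symplectic cone has not been determined for any minimal surface of general type with $b^+>1$.

For coprime integers $2\leq p<q$ with $(p,q)\neq(2,3)$, let
$$
X_{p,q}=\{x^p+y^q+z^{pq}+w^{pq}=0\}\subset \PP(q,p,1,1).
$$
These are smooth, simply connected minimal surfaces of general type, with $b^+\geq 5$ and $K^2=(pq-p-q-2)^2$. For example, $X_{2,5}$ is the classical surface with $K^2=1$ and $p_g=2$.

\begin{theorem*}
The symplectic cone conjecture holds for every $M=X_{p,q}$: a class $e$ contains a symplectic form inducing the complex orientation if and only if $e^2>0$ and $e\cdot K\neq 0$.
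\end{theorem*}

\begin{theorem*}
Let $M$ be a smooth complete intersection surface of general type, for example a surface of degree at least $5$ in $\C P^3$. Every compact subset of $\mathcal{P}_M$ lies in the union of $\mathcal{C}_M$ and finitely many $2$-planes, each spanned by $K$ and an integral class.
\end{theorem*}

We do not decide the remaining planes in the second theorem, and the conjecture for arbitrary surfaces stays open. The first theorem has a consequence for the minimal genus problem.

\begin{corollary*}
Let $A\in H^2(X_{p,q};\Z)$ satisfy $A^2>0$ and $A\cdot K\neq0$. For all large $n$, the minimal genus of a connected embedded surface dual to $nA$ is $1+\frac12(n^2A^2+n|A\cdot K|)$.
\end{corollary*}

Our construction resembles the deformation which Ritter \cite{Ri} used to study exact Lagrangians in ALE spaces. An ALE space has a K\"ahler form $\omega_I$ and a holomorphic form $\omega_J+i\omega_K$. Ritter deforms $\omega_J$ to $\omega_J+\eps\omega_I$, and uses Kronheimer's freedom \cite{Kr} to choose the periods of the space. A question about $\omega_J$ thereby becomes a question about a K\"ahler form in a generic class. Here we work on closed surfaces. We do not need the Floer theory of \cite{Ri}.

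On a closed surface, the sum of a K\"ahler form and the real part of a holomorphic $2$-form is still symplectic. So a class $e$ is symplectic as soon as its $(1,1)$-part is K\"ahler for some complex structure in the deformation family. For a very general complex structure, this only requires the $(1,1)$-part to have positive square and positive degree. The problem is thus to make the $(2,0)$-part of $e$ as small as the intersection form allows.

For a surface of general type the periods cannot be chosen freely. They do become free on a hyperk\"ahler piece which bubbles off at a singular point. The $E_8$ ALE space accounts for the rational directions of negative square in $K^\perp$, and K3 surfaces account for the other rational directions. The irrational directions are reached by the action of the monodromy group.

Several ingredients have appeared before. Dr\u{a}ghici \cite{Dr} added holomorphic forms to K\"ahler forms in order to find symplectic classes which are not K\"ahler. For tori and hyperk\"ahler manifolds, complex structures without curves and dense monodromy orbits are used in \cite{LMS,EV,AV}. The K3 surfaces attached to the singularity $x^2+y^3+z^7$ are classical \cite{Lo}, and their appearance in degenerations of $X_{2,5}$ is studied in \cite{GPSZ}.

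The paper is organized as follows. Section \ref{S:surfaces} collects what we need about the surfaces and their monodromy. Section \ref{S:deformation} reduces the conjecture to the computation of a function $m$ on $K^\perp$. We compute $m$ in rational directions in section \ref{S:bubbles}, and in irrational directions in section \ref{S:irrational}. Section \ref{S:cone} deduces the results above.

\section{Surfaces with large monodromy}\label{S:surfaces}

\subsection{The surfaces}
Throughout, $M$ is either $X_{p,q}$ or a smooth complete intersection surface of general type. We write $H=c_1(\mathcal{O}(1))$, and we identify $H_2$ with $H^2$ by Poincar\'e duality. In both cases $M$ is simply connected, $H$ is ample, and $K=kH$ for some $k\geq1$.

For $X_{p,q}$ we use the following facts from \cite{Dol}. Put $d=pq$. The surface avoids the two singular points of $\PP(q,p,1,1)$, and
$$
H^2=1,\qquad k=d-p-q-2.
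$$
Give $x,y,z$ the degrees $q,p,1$. If a smooth surface of degree $d$ avoiding the singular points has equation $f=0$ in the chart $w=1$, then its holomorphic $2$-forms are
\begin{equation}\label{E:forms}
g\,\frac{dx\wedge dy\wedge dz}{df},\qquad \deg g\leq k.
\end{equation}

Let $\mathcal{U}$ be the connected space of equations of smooth surfaces of the same type as $M$. In the weighted case we require the surfaces to avoid the singular points. A \emph{marked surface} is a point of the universal cover of $\mathcal{U}$. It is a surface $S$ together with a diffeomorphism $M\to S$, defined up to isotopy by parallel transport. We use the marking to identify the cohomology of $S$ with that of $M$.

\subsection{The primitive lattice}
Let $V=H^\perp\subset H^2(M;\Z)$ and $V_\R=V\otimes\R$. We write $U$ for the hyperbolic plane and $E_8$ for the negative definite $E_8$ lattice.

The lattice $V$ is even, because $K$ is characteristic. Its discriminant group $V^*/V$ is cyclic of order at most $H^2$. In particular, $V$ is unimodular for $X_{p,q}$. Its signature is $(2p_g,b^-)$. For $X_{2,5}$ this is $(4,28)$. In all other cases $p_g\geq4$, and $b^-\geq p_g$ by the Miyaoka--Yau inequality.

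An indefinite even lattice with cyclic discriminant group and rank at least $4$ splits off a copy of $U$ \cite[Corollary 1.13.5]{Ni}. We may therefore fix a splitting
$$
V=U_1\oplus V',\qquad V'=U_2\oplus U_3\oplus V_0.
$$
Let $n_i,n_i'$ be an isotropic basis of $U_i$ with $n_i\cdot n_i'=1$.

The \emph{divisibility} of a non-zero $v\in V$ is the positive generator of $v\cdot V$. We call a vector \emph{standard} if it is isotropic and has divisibility one. The standard vectors span $V$, since they include $n_1'$ and $n_1+a-\frac12a^2n_1'$ for all $a\in V'$. In the same way, the standard vectors of $V'$ span $V'$.

\subsection{Transvections}
For $n,a\in V$ with $n^2=n\cdot a=0$, the \emph{Eichler transvection}
$$
E_{n,a}(v)=v+(v\cdot n)a-(v\cdot a)n-\tfrac12a^2(v\cdot n)n
$$
is an isometry of $V$.

\begin{theorem}[Eichler, see {\cite[Proposition 3.3]{GHS}}]\label{T:Eichler}
Suppose an even lattice $L$ has $U\oplus U$ as an orthogonal summand. Let $v_1,v_2$ be primitive vectors with the same square and the same divisibility $\iota$, such that $v_1/\iota=v_2/\iota$ in $L^*/L$. Then a product of Eichler transvections takes $v_1$ to $v_2$.
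\end{theorem}

Let $\Gamma\subset O(V)$ be the monodromy group of the family over $\mathcal{U}$.

\begin{lemma}\label{L:monodromy}
$\Gamma$ contains all Eichler transvections.
\end{lemma}
\begin{proof}
For an even lattice $L$, possibly degenerate, let $O^\#(L)$ be the group of isometries of real spinor norm one which act trivially on the cokernel of $L\to L^*$. This group contains all transvections. For complete intersections of general type, $\Gamma=O^\#(V)$ by Beauville and Ebeling \cite{Be,E2}.

For $X_{p,q}$, the affine part $w=1$ is the Milnor fibre of $x^p+y^q+z^d$. Its Milnor lattice $L$ maps onto $V$, by the exact sequence for the complement of the connected curve $w=0$. This singularity is weighted homogeneous and $\frac1p+\frac1q+\frac1d<1$, so it is not simple, parabolic or hyperbolic. Ebeling \cite{E1} proved that the monodromy group of any such hypersurface singularity is $O^\#(L)$.

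A morsification by linear terms does not change the curve $w=0$, so this monodromy is realized over $\mathcal{U}$. Every transvection of $V$ lifts to a transvection of $L$, and the claim follows.
\end{proof}

\begin{corollary}\label{C:orbits}
The standard vectors form a single $\Gamma$-orbit, and the $\Gamma$-orbit of every $v\in V$ meets $V'$.
\end{corollary}
\begin{proof}
The first claim is Theorem \ref{T:Eichler}. For the second, apply that theorem to the lattice $U_1\oplus U_2$. It moves the component of $v$ in $U_1\oplus U_2$ to a multiple of $n_2+ln_2'$ for some $l$, and it does not change the other components.
\end{proof}

\subsection{Very general surfaces}
The next lemma is the usual Noether--Lefschetz argument.

\begin{lemma}\label{L:NL}
The marked surfaces of Picard number one are dense.
\end{lemma}
\begin{proof}
For $0\neq v\in V$, the marked surfaces on which $v$ has type $(1,1)$ form an analytic subset. By Baire's theorem it suffices to show that this subset is proper.

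If it is not, then on a fixed surface all of $\Gamma v$ has type $(1,1)$. By the Hodge index theorem, $\Gamma v$ is then finite. However, we can choose a standard $n$ with $v\cdot n\neq0$, and a vector $a\perp n$ which is not proportional to $n$. The vectors $E_{n,ja}(v)$, $j\in\Z$, are pairwise distinct.
\end{proof}

\section{Deformation of K\"ahler forms}\label{S:deformation}

\subsection{The size of the $(2,0)$-part}
On a marked surface $S$, a class $v\in V_\R$ has a Hodge decomposition $v=\sigma+v^{1,1}+\bar\sigma$, where $\sigma$ is a holomorphic $2$-form. Put
$$
N_S(v)=(\sigma+\bar\sigma)^2=2\int_S\sigma\wedge\bar\sigma.
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{E:sup}
N_S(v)=2\sup\Big\{\Big|\int_v\tau\Big|^2:\ \tau\in H^{2,0}(S),\ \int_S\tau\wedge\bar\tau=1\Big\}.
\end{equation}

\begin{definition}
Let $m(v)=\inf_S N_S(v)$, where $S$ runs over all marked surfaces.
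\end{definition}

The function $m$ is $\Gamma$-invariant and homogeneous of degree two. It is upper semicontinuous, because it is an infimum of continuous functions. The Hodge index theorem gives $(v^{1,1})^2\leq0$, so
$$
m(v)\geq\max(v^2,0).
$$

\subsection{Construction of the symplectic forms}

\begin{theorem}\label{T:criterion}
Let $e=tH+v$ with $t\neq0$ and $v\in V_\R$. If $e^2>m(v)$, then $e\in\mathcal{C}_M$. For $t>0$, the symplectic form can be chosen to have canonical class $K$.
\end{theorem}
\begin{proof}
In dimension four, $\omega$ and $-\omega$ induce the same orientation, so we may assume $t>0$. The condition $N_S(v)<e^2$ is open in $S$, and it holds for some $S$. By Lemma \ref{L:NL} it holds for some $S$ of Picard number one.

Write $e=\sigma+\alpha+\bar\sigma$ on this surface, with $\alpha$ of type $(1,1)$. Then
$$
\alpha^2=e^2-N_S(v)>0,\qquad \alpha\cdot H=tH^2>0.
$$
Every curve $C\subset S$ is numerically a positive multiple of $H$, so $\alpha\cdot C>0$. By the theorem of Buchdahl and Lamari \cite{Bu,La}, a real $(1,1)$-class on a projective surface which has positive square, positive degree, and positive value on every curve contains a K\"ahler form. Let $\kappa$ be a K\"ahler form in the class $\alpha$, and set
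$$
\omega=\kappa+\sigma+\bar\sigma.
$$
If $I$ is the complex structure of $S$, then $\omega(\xi,I\xi)=\kappa(\xi,I\xi)>0$ for all tangent vectors $\xi\neq0$. So $\omega$ is a symplectic form taming $I$, and its class is $e$. Pull it back to $M$ by the marking.
\end{proof}

\begin{corollary}\label{C:criterion}
If $m(v)=\max(v^2,0)$, then every class in $\mathcal{P}_M$ of the form $tH+v$ lies in $\mathcal{C}_M$.
\end{corollary}
\begin{proof}
For such a class $e$ we have $e^2>0$ and $e^2=t^2H^2+v^2>v^2$.
\end{proof}

\section{Hyperk\"ahler bubbles}\label{S:bubbles}

In this section $M=X_{p,q}$. Thus $V$ is unimodular, $q\geq4$ and $d\geq10$.

\subsection{The degeneration}
Let $r=5$ or $r=7$, and put $f_0=x^2+y^3+z^r$. This polynomial is multiplied by $\eps^{6r}$ under the scaling
$$
\phi_\eps(x,y,z)=(\eps^{3r}x,\eps^{2r}y,\eps^6z).
$$
A \emph{bubble} is a smooth affine surface $Y=\{F=0\}\subset\C^3$, where $F=f_0+F_-$ and
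$$
F_-=\begin{cases}-1&\text{if }r=5,\\
A(z)y+B(z),\quad \deg A\leq4,\ \deg B\leq6,&\text{if }r=7.\end{cases}
$$
Each monomial of $F_-$ scales by a smaller power of $\eps$ than $f_0$ does. Each monomial of $F$ has degree at most $d$ for the degrees $q,p,1$. We write $\Omega=dx\wedge dy\wedge dz/dF$ for the holomorphic symplectic form on $Y$.

Take a general linear combination $f$ of $x^2,y^3,z^r,x^p,y^q,z^d$. It defines a surface $S_0\subset\PP(q,p,1,1)$ of degree $d$ which avoids the singular points. By Bertini's theorem, $S_0$ is smooth away from the origin of the chart $w=1$. In particular it is irreducible. After rescaling the coordinates, $f=f_0+R$, where each monomial of $R$ scales by a larger power of $\eps$ than $f_0$ does.

For small $\eps>0$, consider the polynomial
$$
f+\eps^{6r}\,F_-\circ\phi_\eps^{-1}.
$$
Change its coefficients by at most $\eps^{6r+1}$ so that it defines a member $S_\eps$ of $\mathcal{U}$, and call the result $f_\eps$. As $\eps\to0$,
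\begin{equation}\label{E:limits}
f_\eps\to f,\qquad \eps^{-6r}f_\eps\circ\phi_\eps\to F.
\end{equation}
Put $\Omega_\eps=dx\wedge dy\wedge dz/df_\eps$.

Let $Y_0\subset Y$ be the intersection of $Y$ with a large closed ball, so that $H_2(Y_0)=H_2(Y)$. By the second limit in \eqref{E:limits}, for small $\eps$ there are orientation-preserving embeddings $j_\eps:Y_0\to S_\eps$ such that $\phi_\eps^{-1}\circ j_\eps$ converges smoothly to the inclusion. Hence, uniformly on $Y_0$,
\begin{equation}\label{E:pullback}
j_\eps^*\Omega_\eps=\eps^{6-r}(\Omega+o(1)),\qquad
j_\eps^*g=g(0)+O(\eps^6\|g\|).
\end{equation}
Here $g$ is a polynomial of degree at most $k$, and $\|\cdot\|$ is a fixed norm on the space of such polynomials.

\subsection{The period estimate}

\begin{lemma}\label{L:bubble}
Let $Y$ be a bubble whose intersection form is unimodular. Let $u\in H_2(Y;\Z)$ and $v\in V$ be primitive vectors with $u^2=v^2$. If $r=5$, then $m(v)=0$. If $r=7$, then
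$$
m(v)\leq\frac{2\,\big|\int_u\Omega\big|^2}{\int_Y\Omega\wedge\bar\Omega}.
$$
\end{lemma}
\begin{proof}
The map $j_{\eps*}$ preserves intersection numbers. Its image is orthogonal to $H$, since $j_\eps(Y_0)$ is disjoint from the curve $w=0$. As $H_2(Y;\Z)$ is unimodular, it embeds as an orthogonal summand, so $j_{\eps*}u$ is primitive. By Theorem \ref{T:Eichler} and Lemma \ref{L:monodromy}, we can mark $S_\eps$ so that $j_{\eps*}u=v$.

Let $\tau_\eps$ be a holomorphic $2$-form on $S_\eps$ with $\int\tau_\eps\wedge\bar\tau_\eps=1$ which attains the supremum in \eqref{E:sup}. By \eqref{E:forms} we have $\tau_\eps=g_\eps\Omega_\eps$ with $\deg g_\eps\leq k$.

We claim that $\|g_\eps\|$ is bounded. Fix a compact domain in the smooth affine part of $S_0$. No non-zero polynomial of degree at most $k<d$ vanishes on it, because $S_0$ is irreducible. So integrating $|g|^2$ over this domain defines a positive definite form in $g$. By the first limit in \eqref{E:limits}, $(S_\eps,\Omega_\eps)$ converges smoothly near this domain. Thus $\|g\|^2\leq C\int_{S_\eps}|g|^2\,\Omega_\eps\wedge\bar\Omega_\eps$ with $C$ independent of $\eps$, which proves the claim.

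Put $c_\eps=\eps^{6-r}g_\eps(0)$. By \eqref{E:pullback},
\begin{equation}\label{E:tau}
j_\eps^*\tau_\eps=c_\eps(\Omega+o(1))+O(\eps^{12-r})\quad\text{on }Y_0.
\end{equation}
If $r=5$, then $c_\eps=O(\eps)$. So $\int_v\tau_\eps\to0$, and $m(v)=0$.

Suppose $r=7$. The form $\tau_\eps\wedge\bar\tau_\eps$ is non-negative, so its integral over $j_\eps(Y_0)$ is at most $1$. By \eqref{E:tau},
$$
\limsup_{\eps\to0}|c_\eps|^2\leq\Big(\int_{Y_0}\Omega\wedge\bar\Omega\Big)^{-1}.
$$
In particular $c_\eps$ is bounded, and $\int_v\tau_\eps=c_\eps\int_u\Omega+o(1)$. Therefore
$$
m(v)\leq\limsup_{\eps\to0}N_{S_\eps}(v)\leq\frac{2\,\big|\int_u\Omega\big|^2}{\int_{Y_0}\Omega\wedge\bar\Omega}.
$$
Now let $Y_0$ exhaust $Y$.
\end{proof}

\subsection{ALE bubbles}

\begin{theorem}\label{T:ALE}
If $v\in V$ and $v^2<0$, then $m(v)=0$.
\end{theorem}
\begin{proof}
By homogeneity we may assume that $v$ is primitive. Take $r=5$. Then $Y=\{x^2+y^3+z^5=1\}$ is the ALE space of type $E_8$, with one of its affine complex structures, and $H_2(Y;\Z)=E_8$. By Lemma \ref{L:bubble}, it suffices to find a primitive $u\in E_8$ with $u^2=v^2$.

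Write $-v^2-1=a_1^2+\dots+a_4^2$. In the usual coordinates on $E_8$, the vector $u=(1,a_1,a_2,a_3,a_4,0,0,0)$ has even coordinate sum, so it lies in the lattice. Any lattice vector with a zero coordinate has integer coordinates, so $u$ is primitive.
\end{proof}

\subsection{K3 bubbles}
Write the K3 lattice as $(U\oplus E_8)\oplus T$, where $T=U\oplus U\oplus E_8$. The following is a standard description of K3 surfaces with Picard lattice $U\oplus E_8$. We use \cite[Chapters 7, 11, 14]{Hu} as a reference.

\begin{lemma}\label{L:K3}
For a dense set of positive definite $2$-planes $\Pi\subset T\otimes\R$, there are a bubble $Y$ with $r=7$ and an isometry $H_2(Y;\Z)\cong T$ such that, for all $u\in T$,
$$
\frac{2\,\big|\int_u\Omega\big|^2}{\int_Y\Omega\wedge\bar\Omega}=(\mathrm{pr}_\Pi u)^2.
$$
Here $\mathrm{pr}_\Pi$ is the orthogonal projection to $\Pi$.
\end{lemma}
\begin{proof}
The planes $\Pi$ which are not orthogonal to any non-zero vector of $T$ are dense. Fix one. By the surjectivity of the period map, there is a K3 surface $Z$ with Picard lattice $U\oplus E_8$ whose holomorphic form has real and imaginary parts spanning $\Pi$.

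The surface $Z$ has an elliptic fibration with a section and exactly one reducible fibre, of type $II^*$. The section and the components of this fibre generate the Picard lattice. Let $D$ be their union.

Put the reducible fibre at $z=\infty$. The Weierstrass coefficients have degrees at most $8$ and $12$, and they vanish at infinity to order at least $4$ and exactly $5$ respectively. After rescaling, $Y=Z\setminus D$ therefore has the equation
$$
x^2+y^3+A(z)y+z^7+B(z)=0,\qquad \deg A\leq4,\quad\deg B\leq6.
$$
This affine surface is smooth, because all other fibres are irreducible. The form $\Omega$ extends to a holomorphic form on $Z$.

Since $D$ is a tree of spheres, $H^1(D)=0$. The exact sequence of the pair $(Z,Y)$ then identifies $H_2(Y;\Z)$ with the orthogonal complement of the components of $D$, which is $T$. The stated formula is \eqref{E:sup} on $Z$.
\end{proof}

\begin{theorem}\label{T:K3}
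If $v\in V$ and $v^2\geq0$, then $m(v)=v^2$.
\end{theorem}
\begin{proof}
We may assume that $v$ is primitive, with $v^2=2l$. Let $b_1,b_1'$ and $b_2,b_2'$ be isotropic bases of the two copies of $U$ in $T$, with $b_i\cdot b_i'=1$. Take $u=b_1+lb_1'$. By Lemmas \ref{L:bubble} and \ref{L:K3}, and by continuity in $\Pi$, we have $m(v)\leq(\mathrm{pr}_\Pi u)^2$ for every positive plane $\Pi$.

For $\lambda>0$, let $\Pi$ be spanned by $\lambda b_1+\lambda^{-1}b_1'$ and $b_2+b_2'$. Then
$$
(\mathrm{pr}_\Pi u)^2=\tfrac12(l\lambda+\lambda^{-1})^2,
$$
and the infimum over $\lambda$ is $2l$.
\end{proof}

\section{Irrational classes}\label{S:irrational}

We return to the case where $M$ is any of the surfaces of section \ref{S:surfaces}. A vector in $V_\R$ is called \emph{irrational} if it is not a real multiple of a vector in $V$. Equivalently, its periods $v\cdot V$ are dense in $\R$.

\subsection{Small periods}
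For $0\neq v\in V_\R$, let
$$
\delta(v)=\inf\{|v\cdot n|:\ n\text{ standard},\ v\cdot n\neq0\}.
$$
This function is $\Gamma$-invariant.

\begin{lemma}\label{L:delta}
If $v$ is irrational, then $\delta(v)=0$. If $v\in V$ is primitive, then $\delta(v)\leq H^2$.
\end{lemma}
\begin{proof}
Let $v$ be irrational. By Corollary \ref{C:orbits} we may assume that $s=v\cdot n_1\neq0$. We look for a pair of vectors whose periods are linearly independent over $\Q$, and whose coprime integer combinations are all standard. Dirichlet's approximation theorem then gives $\delta(v)=0$.

If some standard $n\in V'$ has $v\cdot n\notin\Q s$, take the pair $n_1,n$. Otherwise $v\cdot V'\subset\Q s$, and so $v\cdot n_1'\notin\Q s$. In that case take $n_1\pm n_2$ and $n_1'\mp n_2'$, choosing the sign so that the first period is non-zero. These two vectors span a primitive isotropic sublattice of $U_1\oplus U_2$.

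Now let $v\in V$ be primitive, with divisibility $\iota$. Since $v/\iota$ has order $\iota$ in $V^*/V$, we have $\iota\leq H^2$. Write $v=\iota a+v'$ with $a\in U_1$ and $v'\in V'$. The vector
$$
v_1=\iota\big(n_1'+\tfrac12a^2n_1\big)+v'
$$
is primitive, and it has the same square, divisibility and discriminant class as $v$. By Theorem \ref{T:Eichler} it lies in $\Gamma v$, and $v_1\cdot n_1=\iota$.
\end{proof}

\subsection{Limits of monodromy orbits}

\begin{theorem}\label{T:limit}
Suppose that $0\neq v_j\in V_\R$ satisfy $v_j^2\to c$ and $\delta(v_j)\to0$. Then $m(v_j)\to\max(c,0)$. In particular, $m(v)=\max(v^2,0)$ for every irrational $v$.
\end{theorem}
\begin{proof}
Only the upper bound needs proof. Passing to a subsequence, we may assume that $m(v_j)$ tends to a limit $\mu\in[0,\infty]$. Let $\mathcal{L}\subset V_\R$ be the set of all limits of subsequences of $\gamma_jv_j$, for arbitrary $\gamma_j\in\Gamma$. This set is closed and $\Gamma$-invariant. By upper semicontinuity,
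\begin{equation}\label{E:usc}
\mu\leq m(u)\quad\text{for all }u\in\mathcal{L}.
\end{equation}

We claim that $\mathcal{L}$ contains the quadric $\{u\in V'_\R:u^2=c\}$. Irrational vectors are dense in this quadric, so let $u$ be one of them. Choose $u_j\in V'_\R$ with $u_j\to u$ and $u_j^2=v_j^2$.

By Corollary \ref{C:orbits}, after acting by $\Gamma$ we can write
$$
v_j=y_jn_1+\delta_jn_1'+v_j',\qquad v_j'\in V'_\R,\quad 0\neq\delta_j\to0.
$$
For $a\in V'$, the transvection $E_{n_1,a}$ preserves $\delta_j$ and adds $\delta_ja$ to $v_j'$. So we can arrange that $v_j'=u_j+O(\delta_j)$. Then
$$
2y_j\delta_j=v_j^2-(v_j')^2=O(\delta_j),
$$
so the $y_j$ are bounded. Hence $u+yn_1\in\mathcal{L}$ for some $y\in\R$. Now
$$
E_{n_1,a}(u+yn_1)=u+(y-u\cdot a)n_1,
$$
and the numbers $u\cdot a$ are dense in $\R$. Therefore $u\in\mathcal{L}$, as claimed.

If $c=0$, then $0\in\mathcal{L}$, and \eqref{E:usc} gives $\mu=0$. If $c\neq0$, then by Corollary \ref{C:orbits} the set $\mathcal{L}$ contains every real multiple of a vector in $V$ which has square $c$. Since $\mathcal{L}$ is closed, it contains every $u\in V_\R$ with $u^2=c$.

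For $c>0$, take $u=\sigma+\bar\sigma$, where $\sigma$ is a suitably scaled holomorphic form on $M$. Then $m(u)=c$.

For $c<0$, we need some $u$ of negative square with $m(u)=0$. For $X_{p,q}$ this is provided by Theorem \ref{T:ALE}. For a complete intersection, choose a smooth member of the family which contains a line $\ell$. Then $[\ell]-H/H^2$ is a non-zero primitive class of type $(1,1)$, and we take $u$ to be a multiple of it.

In both cases \eqref{E:usc} gives $\mu\leq\max(c,0)$. The last statement follows by taking a constant sequence and using Lemma \ref{L:delta}.
\end{proof}

\section{The symplectic cone}\label{S:cone}

\subsection{The constraint on symplectic classes}
We recall why $\mathcal{C}_M\subset\mathcal{P}_M$. Let $\omega$ be a symplectic form inducing the complex orientation, with canonical class $K_\omega$. Since $b^+>1$, Taubes \cite{T1,T2} showed that $K_\omega$ is a Seiberg--Witten basic class, and that $K_\omega\cdot[\omega]>0$ unless $K_\omega$ is torsion. The only basic classes of a minimal surface of general type are $\pm K$ \cite{Wi}. Hence $K\cdot[\omega]\neq0$.

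\subsection{The surfaces $X_{p,q}$}

\begin{theorem}\label{T:main}
For $M=X_{p,q}$ we have $\mathcal{C}_M=\mathcal{P}_M$.
\end{theorem}
\begin{proof}
By Corollary \ref{C:criterion}, it suffices to show that $m(v)=\max(v^2,0)$ for all $v\in V_\R$. For multiples of integral vectors this follows from Theorems \ref{T:ALE} and \ref{T:K3}. For irrational vectors it follows from Theorem \ref{T:limit}.
\end{proof}

\begin{corollary}
Let $A\in H^2(X_{p,q};\Z)$ satisfy $A^2>0$ and $A\cdot K\neq0$. For all large $n$, the minimal genus of a connected embedded surface dual to $nA$ is $1+\frac12(n^2A^2+n|A\cdot K|)$.
\end{corollary}
\begin{proof}
Reversing the orientation of the surface if necessary, we may assume $A\cdot K>0$. By Theorem \ref{T:criterion} and the proof of Theorem \ref{T:main}, there is a symplectic form in the class $A$ with canonical class $K$. For large $n$, Donaldson \cite{Don} constructs a connected symplectic surface dual to $nA$. Its genus is the stated number, by the adjunction formula. A symplectic surface of non-negative self-intersection minimizes genus in its homology class \cite{MST}.
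\end{proof}

\subsection{Complete intersections}

\begin{theorem}
Let $M$ be a smooth complete intersection surface of general type. Every compact subset of $\mathcal{P}_M$ lies in the union of $\mathcal{C}_M$ and finitely many $2$-planes, each spanned by $K$ and an integral class.
\end{theorem}
\begin{proof}
Suppose $e=tH+v$ lies in $\mathcal{P}_M\setminus\mathcal{C}_M$. By Corollary \ref{C:criterion} and Theorem \ref{T:limit}, $v$ is a non-zero multiple of a primitive vector of $V$.

If the theorem fails, there are classes $e_j=t_jH+v_j$ in $\mathcal{P}_M\setminus\mathcal{C}_M$ which lie in pairwise distinct planes and converge to some $e=tH+v\in\mathcal{P}_M$. Write $v_j=s_ja_j$ with $a_j\in V$ primitive. The $a_j$ are pairwise distinct and the $v_j$ are bounded, so $s_j\to0$. By Lemma \ref{L:delta}, $\delta(v_j)\to0$. Theorem \ref{T:limit} now gives
$$
\lim m(v_j)=\max(v^2,0)<e^2=\lim e_j^2.
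$$
So $e_j\in\mathcal{C}_M$ for large $j$ by Theorem \ref{T:criterion}, which is a contradiction.
\end{proof}

\begin{remark}
The bubbles of section \ref{S:bubbles} have unimodular intersection forms, so their primitive classes have divisibility one in $V$. When $H^2=1$, this accounts for every primitive vector. For a complete intersection, $V$ also contains primitive vectors of higher divisibility, and these bubbles do not reach them.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AV} E.~Amerik and M.~Verbitsky, \emph{Teichm\"uller space for hyperk\"ahler and symplectic structures}, J. Geom. Phys. 97 (2015).

\bibitem{Be} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in Lecture Notes in Math. 1194, Springer, 1986.

\bibitem{Bu} N.~Buchdahl, \emph{On compact K\"ahler surfaces}, Ann. Inst. Fourier 49 (1999).

\bibitem{Dol} I.~Dolgachev, \emph{Weighted projective varieties}, in Lecture Notes in Math. 956, Springer, 1982.

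\bibitem{Don} S.~K.~Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

\bibitem{DL} J.~G.~Dorfmeister and T.-J.~Li, \emph{The relative symplectic cone and $T^2$-fibrations}, J. Symplectic Geom. 8 (2010).

\bibitem{Dr} T.~Dr\u{a}ghici, \emph{The K\"ahler cone versus the symplectic cone}, Bull. Math. Soc. Sci. Math. Roumanie 42 (1999).

\bibitem{E1} W.~Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. 77 (1984).

\bibitem{E2} W.~Ebeling, \emph{An example of two homeomorphic, nondiffeomorphic complete intersection surfaces}, Invent. Math. 99 (1990).

\bibitem{EV} M.~Entov and M.~Verbitsky, \emph{Unobstructed symplectic packing for tori and hyperk\"ahler manifolds}, J. Topol. Anal. 8 (2016).

\bibitem{GPSZ} P.~Gallardo, G.~Pearlstein, L.~Schaffler and Z.~Zhang, \emph{Unimodal singularities and boundary divisors in the KSBA moduli of a class of Horikawa surfaces}, Math. Nachr. 297 (2024).

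\bibitem{Ge} H.~Geiges, \emph{Symplectic structures on $T^2$-bundles over $T^2$}, Duke Math. J. 67 (1992).

\bibitem{GHS} V.~Gritsenko, K.~Hulek and G.~K.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009).

\bibitem{Hu} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{Kr} P.~B.~Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).

\bibitem{La} A.~Lamari, \emph{Le c\^one k\"ahl\'erien d'une surface}, J. Math. Pures Appl. 78 (1999).

\bibitem{LMS} J.~Latschev, D.~McDuff and F.~Schlenk, \emph{The Gromov width of $4$-dimensional tori}, Geom. Topol. 17 (2013).

\bibitem{Li} T.-J.~Li, \emph{The space of symplectic structures on closed $4$-manifolds}, in Third International Congress of Chinese Mathematicians, AMS/IP Stud. Adv. Math. 42, 2008.

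\bibitem{LL} T.-J.~Li and A.-K.~Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of $4$-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).

\bibitem{Lo} E.~Looijenga, \emph{The smoothing components of a triangle singularity II}, Math. Ann. 269 (1984).

\bibitem{MST} J.~W.~Morgan, Z.~Szab\'o and C.~H.~Taubes, \emph{A product formula for the Seiberg--Witten invariants and the generalized Thom conjecture}, J. Differential Geom. 44 (1996).

\bibitem{Ni} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).

\bibitem{Ri} A.~F.~Ritter, \emph{Deformations of symplectic cohomology and exact Lagrangians in ALE spaces}, Geom. Funct. Anal. 20 (2010).

\bibitem{T1} C.~H.~Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).

\bibitem{T2} C.~H.~Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).

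\bibitem{Wi} E.~Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).

\end{thebibliography}

\end{document}
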